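\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathcal{E}}
\newcommand\F{\mathcal{F}}
\newcommand\D{\mathcal{D}}
\newcommand\NN{\mathcal{N}}
\newcommand\Rp{(\mathrm{R}_p)}
\newcommand\Rloc{(\mathrm{R}_p^{\mathrm{loc}})}
\newcommand\dom{\operatorname{dom}}
\newcommand\supp{\operatorname{supp}}
\newcommand\vol{\operatorname{vol}}

\begin{document}

\title{Riesz transforms on connected sums of arbitrary complete manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
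\subjclass{42B20 (primary), 58J05, 31C12 (secondary).}
\keywords{Riesz transform, connected sums, resolvent estimates, $p$-hyperbolicity, non-doubling spaces}

\begin{abstract}
For every $p>2$ we give a necessary and sufficient condition for the Riesz transform to be bounded on $L^p$ of a connected sum of finitely many complete Riemannian manifolds. Nothing is assumed about curvature, volume growth, Sobolev inequalities or heat kernels. The condition is that the Riesz transform be bounded on $L^p$ of each summand, and that any two summands either be both $p$-hyperbolic or have `joint dimension' less than $p/(p-1)$. The joint dimension is read off from the rate at which the resolvents diverge at zero energy.

This solves the gluing problem of Carron, Coulhon and Hassell. It also shows that boundedness of the Riesz transform on a connected complete manifold is unaffected by any change of metric and topology in a compact set. For summands of nonnegative Ricci curvature the condition is explicit in terms of volume growth.
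\end{abstract}

\maketitle

\section{Introduction}

In this paper a \emph{manifold} is a smooth, complete, connected, non-compact Riemannian manifold of dimension $N\ge2$, and $\Delta$ is its nonnegative Laplacian. The Riesz transform $T=\nabla\Delta^{-1/2}$, taken to be zero on $\ker\Delta$, is a contraction on $L^2$. We say that $\Rp$ holds if $\|Tf\|_p\le C\|f\|_p$ for all $f\in L^2\cap L^p$. Chen, Jiang, Li and Li \cite{CJLL} recently proved that on every manifold $T$ is of weak type $(1,1)$ and $\Rp$ holds for $1<p\le2$. We are therefore concerned with $p>2$, and we write $p'=p/(p-1)$.

In this range $\Rp$ can be destroyed by taking connected sums. Coulhon and Duong \cite{CD} discovered this for $\R^n\#\R^n$, and Carron, Coulhon and Hassell \cite{CCH} showed that the exact range for that manifold is $1<p<n$ when $n\ge3$. They asked \cite[Open Problem 8.2]{CCH} for the conditions under which $\Rp$ passes from several manifolds to their connected sum.

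Let us fix the terminology. A \emph{core} of a manifold is a compact connected domain with smooth boundary. We call a manifold $M$ a connected sum of $M_1,\dots,M_l$, and write
\begin{equation}\label{defM}
M=M_1\#\cdots\#M_l,
\end{equation}
if there are cores $K\subset M$ and $K_i\subset M_i$ such that $M\setminus K$ is isometric, up to the boundary, to the disjoint union of the sets $M_i\setminus K_i$. Using cores instead of general compact sets is no restriction, since the sets can be enlarged. We do not require $M_i\setminus K_i$ to be connected. We allow $l=1$, in which case $M$ is a compact perturbation of $M_1$.

Hassell and Sikora \cite{HS2} treated summands $\R^{n_i}\times\mathcal M_i$ with $\mathcal M_i$ compact and $n_i\ge3$, and found the range $1<p<\min n_i$. Our starting point is the following theorem of Hassell, Nix and Sikora, in which one summand is parabolic.

\begin{theorem}[{\cite[Theorem 1.2]{HNS}}]\label{thm:HNS}
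Let $\mathcal M_\pm$ be compact and $n_+\ge3$. On $(\R^2\times\mathcal M_-)\#(\R^{n_+}\times\mathcal M_+)$ the operator $T$ has weak type $(1,1)$, and $\Rp$ holds exactly for $1<p\le2$.
\end{theorem}

We shall determine the range of $p$ for arbitrary summands. Two invariants are involved. For a core $K\subset M$ put $\rho_K=1_K/\vol K$. The manifold $M$ is \emph{$p$-hyperbolic} if $|\langle u,\rho_K\rangle|\le C\|\nabla u\|_p$ for all $u\in C_c^\infty(M)$, or equivalently if $K$ has positive $p$-capacity. Next, put
\[
\gamma_M(k)=\big\langle(\Delta+k^2)^{-1}\rho_K,\rho_K\big\rangle,\qquad 0<k\le1 .
\]
The choice of $K$ does not affect $p$-hyperbolicity, and affects $\gamma_M$ only by a bounded factor.

\begin{definition}
Given manifolds $M_1,M_2$, let $W(k)=k^{-2}\big(\gamma_{M_1}(k)+\gamma_{M_2}(k)\big)^{-1}$. The \emph{joint dimension} $\nu(M_1,M_2)$ is the infimum of the numbers $d\ge0$ for which there is a constant $C$ with
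\begin{equation}\label{defnu}
W(k)\le C(\lambda/k)^d\,W(\lambda),\qquad 0<k\le\lambda\le1 .
\end{equation}
\end{definition}

Since $\gamma_M$ is decreasing, $0\le\nu\le2$. For two products $\R^{n_i}\times\mathcal M_i$ one has $\nu=\min(n_1,n_2,2)$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $M=M_1\#\cdots\#M_l$ with $l\ge1$, and let $2<p<\infty$. Then $\Rp$ holds on $M$ if and only if both of the following conditions hold.
\begin{enumerate}[\rm(i)]
\item $\Rp$ holds on every $M_i$.
\item For every pair $i\ne j$, either $M_i$ and $M_j$ are both $p$-hyperbolic, or $\nu(M_i,M_j)<p'$.
\end{enumerate}
\end{theorem}

For $l=1$ this says that $\Rp$ is invariant under all compact perturbations. If $l\ge2$ and the summands are non-parabolic, that is, the $\gamma_{M_i}$ are bounded, it says that $\Rp$ holds on $M$ exactly when each summand is $p$-hyperbolic and satisfies $\Rp$. It also shows that in Theorem~\ref{thm:HNS} the second summand can be any non-parabolic manifold.

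Under heat kernel bounds, condition (ii) becomes a condition on the volumes $V_i(r)$ of the balls of radius $r$ about a fixed point of $M_i$.

\begin{corollary}\label{cor:vol}
Let $2<p<\infty$, and suppose that each $M_i$ satisfies $\Rp$ and two-sided Gaussian (Li--Yau) heat kernel bounds. Then $\Rp$ holds on $M_1\#\cdots\#M_l$ if and only if, for every pair $i\neq j$, the function $v=\min(V_i,V_j)$ satisfies one of the following:
\begin{gather}
\int_1^\infty\Big(\frac r{v(r)}\Big)^{1/(p-1)}dr<\infty;\label{vol1}\\
\frac{v(R)}{v(r)}\le C\Big(\frac Rr\Big)^d\quad\text{for some $d<p'$ and all } 1\le r\le R.\label{vol2}
\end{gather}
In particular, if $l\ge2$ and $V_i(r)\simeq r^{d_i}$ for $r\ge1$, with $1\le d_1\le\dots\le d_l$, then $\Rp$ holds if and only if
\[
p<\min_{i<l}\ \max(d_i,d_i'),\qquad\text{where } 1'=\infty .
\]
\end{corollary}

\begin{remark}
The hypotheses of the corollary hold for all $p$ on manifolds of nonnegative Ricci curvature \cite{Ba,LY} and on the products $\R^n\times\mathcal M$ (see \cite{ACDH}). So it contains the results of \cite{HS2,HNS} for $p>2$. Here are three further examples.
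\begin{enumerate}[(a)]
\item On $(\R\times S^{N-1})\#\R^N$, $\Rp$ holds for all $1<p<\infty$.
\item On the connected sum of a plane and a paraboloid of revolution ($d_1=3/2$), $\Rp$ holds exactly for $1<p<3$.
\item Let $2<p_0<N$. Give $\R^N$ a metric $dr^2+f(r)^2d\theta^2$ with $f$ concave and $f^{N-1}\simeq r^{p_0-1}(\log r)^{p_0}$ at infinity. The curvature is nonnegative, and on the sum of two copies $\Rp$ holds exactly for $1<p\le p_0$, endpoint included.
\end{enumerate}
\end{remark}

The proofs in \cite{CCH,HS2,HNS} rest on a parametrix for the low energy resolvent, built from precise information on each end. No such information is available here, and we use exact identities instead. We first show that $\Rp$ is unchanged when a core is collapsed to a point. After collapsing, a connected sum of two manifolds becomes two spaces joined at a point, and joining them changes the resolvent by an operator of rank one. We estimate the integral of this operator over the energy using only the Markov property and the functional calculus. The strict inequality $\nu<p'$ is forced by our key lemma, Lemma~\ref{lem:key}, a lower bound for the gradient of a Green function between two of its level sets.

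Several ingredients are borrowed. The splitting of $T$ into low and high energies is that of \cite{CCH,HS2,HNS}. Collapsing a set is known as shorting or darning \cite{CF}, and the rank one identity is Krein's resolvent formula. The choice of signs in Lemma~\ref{lem:abs} is the device behind the weak quadratic estimates of \cite{CDMY}. The relation between $p$-hyperbolicity and local bounds for $\Delta^{-1/2}$ comes from Devyver \cite{De}.

We finish with the closest earlier work. Carron \cite{Ca} proved stability of $\Rp$ under gluing for $n'<p<n$, assuming a lower Ricci bound and a Sobolev inequality of dimension $n>3$. Devyver \cite{De}, still under a Ricci bound and a Sobolev inequality, showed that $p$-hyperbolicity is the relevant condition, and treated compact perturbations of manifolds with one end. Jiang \cite{Ji} and Jiang and Lin \cite{JL} obtained gluing and perturbation theorems under volume doubling and Gaussian bounds. The exponent $d'$ for dimensions $d<2$ appeared in a one-dimensional model studied by Hassell and Sikora \cite{HS1}; see also He \cite{He1}. Connected sums with $p<2$ were treated in \cite{JLL}. Most recently, He has proved a gluing theorem for the reverse Riesz inequality under Sobolev or Nash inequalities \cite{He2}, and estimates for $T$ modulo harmonic gradients under curvature assumptions or for product ends \cite{He3}.

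\section{Connected sums and collapsed spaces}

From now on $2<p<\infty$ is fixed. Functions are real valued, except in complex interpolation. Operator bounds on $L^s$ are understood on $L^2\cap L^s$. Constants never depend on the spectral parameters $k,\kappa,\lambda$ or on the truncation parameter $\eta\in(0,1)$.

\subsection{Collapsing a core}
Let $K$ be a core of $M$, let $E=M\setminus K$, and let $m>0$. We denote by $[E,m]$ the measure space $E\cup\{o\}$, where $o$ is an atom of mass $m$. Functions on $[E,m]$ are identified with functions on $M$ that are constant on $K$. The form domain $\F$ consists of those that lie in $W^{1,2}(M)$. Equivalently, $u|_E\in W^{1,2}(E)$ and the trace of $u$ on $\partial E$ is the constant $u(o)$. Thus $[E,m]$ depends only on $E$ and $m$.

By a \emph{space with exterior $E$} we mean one of the following: the manifold $M$, with $\F=W^{1,2}(M)$; a space $[E,m]$; or, when $E=E_1\sqcup E_2$ comes from a connected sum, the disjoint union $[E_1,1]\sqcup[E_2,1]$. In each case $\int|\nabla u|^2$ is a Dirichlet form on $\F$. We call its generator $\Delta$, and write
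\[
H=\Delta^{1/2},\qquad R(k)=(\Delta+k^2)^{-1},\qquad \E_k(u,v)=\langle\nabla u,\nabla v\rangle+k^2\langle u,v\rangle .
\]
The Riesz transform is the $L^2$ contraction $T$ that vanishes on $\ker\Delta$ and satisfies $THu=\nabla u$ for $u\in\F$. So $\Rp$ makes sense on every space. A subscript will indicate the space when necessary. The operator $k^2R(k)$ is a positive contraction on every $L^s$, and therefore
\begin{equation}\label{contr}
\|\Delta R(k)\|_{s\to s}\le2,\qquad 1\le s\le\infty .
\end{equation}

Let $X$ be $M$ or $[E,m]$, and let $K\Subset\Omega\Subset\Omega'$ be cores, each in the interior of the next. Write $\Omega_X$ for the interior of $\Omega$ if $X=M$, and for the interior of $\Omega\setminus K$ otherwise. For $u\in\dom\Delta$, $0\le k\le1$ and $2\le s<\infty$, the standard local elliptic estimates \cite[Chapter 9]{GT} give
\begin{equation}\label{ell}
\|u\|_{W^{2,s}(\Omega_X)}\le C\big(\|(\Delta+k^2)u\|_{L^s(\Omega'_X)}+\|u\|_{L^1(\Omega')}\big).
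\end{equation}
In the collapsed case one uses that $u-u(o)$ vanishes on $\partial K$ and that $|u(o)|\le C\|u\|_{L^1(\Omega')}$. The estimate is local, so it applies with $k=0$ and $s>N$ to $u$ minus its mean on $\Omega'$. The Sobolev and Poincar\'e inequalities then give
\begin{equation}\label{ellgrad}
\|\nabla u\|_{L^\infty(\Omega)}\le C\big(\|\Delta u\|_{L^\infty(\Omega')}+\|\nabla u\|_{L^1(\Omega')}\big).
\end{equation}

We use the maximum principle in the following form. If $k>0$ and $w\in W^{1,2}(M)$ solves $(\Delta+k^2)w=0$ on $E$, then $\|w\|_\infty=\|w\|_{L^\infty(K)}$. To see this, test the equation with $(\pm w-\|w\|_{L^\infty(K)})_+$.

Fix cores $K\Subset\Omega_1\Subset\Omega_2\Subset\Omega_3$, and a smooth function $\chi$ which equals $1$ near $K$ and is supported in the interior of $\Omega_1$. Put $\phi=1-\chi$ and
\[
Qu=\chi\,\big(u-\langle u,\rho_K\rangle\big).
\]
Then $u-Qu$ equals the constant $\langle u,\rho_K\rangle$ on $K$, and by the Poincar\'e inequality
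\begin{equation}\label{Q}
\|Qu\|_{W^{1,s}(M)}\le C\|\nabla u\|_{L^s(\Omega_1)},\qquad s=2,\,p .
\end{equation}

\subsection{Spectral multipliers}
We need the multiplier theorem of Stein and Cowling \cite{Co} for generators of symmetric contraction semigroups. It implies that, for $\psi$ bounded and holomorphic on the sector $|\arg z|<3\pi/4$,
\[
\|\psi(\Delta)\|_{s\to s}\le C_s\sup|\psi|,\qquad 1<s<\infty.
\]
(All our multipliers extend continuously to $z=0$, which defines them on $\ker\Delta$.) On this sector $|z+k^2|\ge c(|z|+k^2)$. Hence, on any space and for any bounded measurable function $a$,
\begin{equation}\label{mult}
\|kHR(k)\|_{s\to s}\le C_s,\qquad \Big\|H\int_\eta^1a(k)R(k)\,dk\Big\|_{s\to s}\le C_s\|a\|_\infty .
\end{equation}
In particular, $\Rp$ implies
\begin{equation}\label{multR}
\Big\|\nabla\int_\eta^1a(k)R(k)f\,dk\Big\|_p\le C\|a\|_\infty\|f\|_p .
\end{equation}
By the spectral theorem we have, with convergence in $L^2$,
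\begin{equation}\label{sqrt}
Hu=\frac2\pi\int_0^\infty\Delta R(\lambda)u\,d\lambda\quad(u\in\dom\Delta),\qquad
Tf=\lim_{\eta\to0}\frac2\pi\nabla\int_\eta^\infty R(k)f\,dk .
\end{equation}

We say that $\Rloc$ holds if $\nabla(1+\Delta)^{-1/2}$ is bounded on $L^p$. We also set
\[
L_\eta=\int_\eta^1R(k)\,dk,\qquad S=(1+\Delta)^{-N}.
\]

\begin{lemma}\label{lem:split}
On any space, $\Rp$ implies $\Rloc$. Conversely, if $\Rloc$ holds and either $\nabla L_\eta$ or $\nabla L_\eta S$ is bounded on $L^p$ uniformly in $\eta$, then $\Rp$ holds.
\end{lemma}

\begin{proof}
For the first statement use the multiplier $z^{1/2}(1+z)^{-1/2}$. For the second, since $S$ is a contraction, we may assume the bound on $\nabla L_\eta S$. We have $\int_\eta^\infty R(k)\,dk=L_\eta S+(1+\Delta)^{-1/2}\psi_\eta(\Delta)$, where
\[
\psi_\eta(z)=(1+z)^{1/2}\Big(\int_1^\infty\frac{dk}{z+k^2}+\big(1-(1+z)^{-N}\big)\int_\eta^1\frac{dk}{z+k^2}\Big).
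\]
These functions are uniformly bounded on the sector. Now apply \eqref{sqrt} and Fatou's lemma.
\end{proof}

\subsection{Green functions}
On $[E,m]$ let $\delta=m^{-1}1_{\{o\}}$, $g_k=R(k)\delta$ and $\gamma(k)=g_k(o)$. Thus
\begin{equation}\label{green}
\E_k(g_k,u)=u(o),\qquad u\in\F .
\end{equation}
The maximum principle, $L^1$ contractivity and \eqref{green} give
\begin{equation}\label{gbounds}
0\le g_k\le\gamma(k),\qquad \|g_k\|_1\le k^{-2},\qquad \|\nabla g_k\|_2^2\le\gamma(k).
\end{equation}
By the resolvent identity, $g_k$ is pointwise nonincreasing in $k$. By the spectral theorem, $k^2\gamma(k)$ is continuous, nondecreasing and at most $1/m$.

\begin{lemma}\label{lem:gamma}
\begin{enumerate}[\rm(a)]
\item For $0<k\le1$ we have $\gamma(k)\simeq\gamma_M(k)$, whatever cores and mass are used.
\item If $|u(o)|\le C\|\nabla u\|_p$ for all $u\in C_c^\infty(M)$ that are constant on $K$, then $M$ is $p$-hyperbolic. If $M$ is $p$-hyperbolic, this inequality holds for all $u\in W^{1,p}(M)$ that are constant on $K$.
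\item If $M=M_1\#\cdots\#M_l$, then $\gamma_M\simeq\min_i\gamma_{M_i}$. If some $M_i$ is $p$-hyperbolic, so is $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
\gamma_M(k)=\sup_{u\in W^{1,2}(M)}\frac{\langle u,\rho_K\rangle^2}{\E_k(u,u)},\qquad
\frac1{\gamma(k)}=\min\{\E_k(u,u):u\in\F,\ u(o)=1\}.
\]
Changing $K$ changes $\langle u,\rho_K\rangle$ by at most $C\|\nabla u\|_s$, for $s=2$ or $p$. So $p$-hyperbolicity is unaffected, and $\gamma_M^{1/2}$ changes by a bounded amount. Since $\gamma_M(k)\ge\gamma_M(1)>0$, this is a bounded factor. Changing $m$ changes $\E_k$ by a bounded factor. For $m=\vol K$ we have $\gamma\le\gamma_M$, and replacing $u$ by $u-Qu$ gives $\gamma_M\le C\gamma$, by \eqref{Q}. This proves (a).

The same replacement proves the first part of (b). The second part holds because $C_c^\infty(M)$ is dense in $W^{1,p}(M)$, by completeness.

For (c), let $E_i=M_i\setminus K_i$. The minimum above for $[E,l]$ is the sum of the minima for the spaces $[E_i,1]$, so (a) gives the first claim. For the second, restrict $u$ to $E_i$, extend it by a constant to $K_i$, and use (b).
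\end{proof}

\subsection{The key lemma}
The next estimate shows that an energy $\lambda>k$ contributes a definite amount to $\|\nabla g_k\|_p^p$, and it locates this contribution.

\begin{lemma}[Key lemma]\label{lem:key}
On $[E,m]$, let $0<k\le\lambda$ satisfy $k^2\gamma(k)\le\frac12\lambda^2\gamma(\lambda)$. Put $\tau=\gamma(\lambda)/32$ and $A=\{\tau<\gamma(k)-g_k<2\tau\}$. Then
\[
\int_A|\nabla g_k|^p\ge 128^{-p/2}\,\lambda^{p-2}\gamma(\lambda)^{p-1}.
\]
\end{lemma}

\begin{proof}
Let $D=\gamma(k)-g_k$. Since $2\tau<\gamma(k)$, the function $(2\tau-D)_+$ belongs to $\F$. Using it in \eqref{green} gives
\[
\int_{\{D<2\tau\}}|\nabla g_k|^2\le2\tau .
\]
Let $\zeta=\min\{1,(2-D/\tau)_+\}$ and $h=g_\lambda/\gamma(\lambda)$. Both lie in $\F$, take values in $[0,1]$, and equal $1$ at $o$. Using $\zeta h$ in \eqref{green} gives
\[
1=\frac1\tau\int_Ah|\nabla g_k|^2+\int\zeta\,\nabla g_k\cdot\nabla h+k^2\int g_k\zeta h .
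\]
By \eqref{gbounds}, $\|\nabla h\|_2^2\le1/\gamma(\lambda)$ and $\|h\|_1\le1/(\lambda^2\gamma(\lambda))$. So the second term is at most $(2\tau/\gamma(\lambda))^{1/2}=1/4$, and the third is at most $k^2\gamma(k)\|h\|_1\le1/2$. H\"older's inequality now gives
\[
\frac{\gamma(\lambda)}{128}\le\int_Ah|\nabla g_k|^2\le\|\nabla g_k\|_{L^p(A)}^2\,\big(\lambda^2\gamma(\lambda)\big)^{-(p-2)/p},
\]
which is the claim.
\end{proof}

\section{Comparison of resolvents at low energy}

\subsection{Two consequences of the Riesz inequality}

\begin{lemma}\label{lem:bdd}
Suppose that $\Rp$ holds on some space with exterior $E$. If $0<k\le1$ and $w\in W^{1,2}(E)$ is a bounded solution of $(\Delta+k^2)w=0$ on $E$, then $\|\nabla(\phi w)\|_p\le C\|w\|_\infty$.
\end{lemma}

\begin{proof}
We work on the space where $\Rp$ holds, and normalize $\|w\|_\infty=1$. The function $v=(\Delta+k^2)(\phi w)$ is supported in $\supp\nabla\phi$, and $|v|\le C$ by interior estimates. Since $\phi w\in\F$, we have $\phi w=R(k)v$. By \eqref{contr}, the function
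\[
\Delta R(\lambda)(\phi w)=R(\lambda)\Delta R(k)v
\]
has norm at most $C$ in $L^\infty$, and at most $C\lambda^{-2}$ in $L^1$ and in $L^p$. Its $L^p$ norm is therefore at most $C\min(\lambda^{-2/p},\lambda^{-2})$. This is integrable in $\lambda$ because $p>2$. So \eqref{sqrt} gives $\|H(\phi w)\|_p\le C$, and we apply $\Rp$.
\end{proof}

For $F\in L^2\cap L^p$ write $\NN(F)=\|F\|_p+\|F\|_{L^\infty(\Omega_3)}$. Applying \eqref{ell} with $k=1$ and the Sobolev embedding $N$ times, on a decreasing sequence of cores, gives
\begin{equation}\label{smooth}
\NN(Sf)\le C\|f\|_p
\end{equation}
on $M$ and on $[E,m]$.

\begin{lemma}\label{lem:abs}
Let $X$ be $M$ or $[E,m]$, and let $\NN(F)<\infty$. Then $\|\Delta R(k)F\|_{L^\infty(\Omega_2)}\le C\NN(F)$ for $0<k\le1$. If $\Rp$ holds on $X$, then also
\[
\int_0^1\|\nabla R(k)F\|_{L^\infty(\Omega_2)}\,dk\le C\NN(F).
\]
\end{lemma}

\begin{proof}
Choose cores $\Omega_2\Subset\Omega\Subset\Omega'\Subset\Omega_3$, and let $u_k=R(k)F$. Since $\|k^2u_k\|_p\le\|F\|_p$, estimate \eqref{ell} bounds $k^2u_k$ on $\Omega'$ by $C\NN(F)$. The same bound follows for $\Delta u_k=F-k^2u_k$. Estimate \eqref{ell} also shows that $k\mapsto u_k$ is continuous from $(0,1]$ to $C^1(\overline{\Omega_X})$.

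Assume $\Rp$. For $|a|\le1$, apply \eqref{ellgrad} and \eqref{multR} to $\int_\eta^1a(k)u_k\,dk$. This gives
\[
\Big|\int_\eta^1a(k)\nabla u_k(x)\,dk\Big|\le C\NN(F)\qquad\text{for every }x\in\Omega_X,
\]
with $C$ independent of $a$ and $x$. Fix $x$, and take for $a(k)$ the sign of one component of $\nabla u_k(x)$ in an orthonormal basis. Summing over the components and letting $\eta\to0$, we get $\int_0^1|\nabla u_k(x)|\,dk\le C\NN(F)$. Integration in $x$ gives $\int_0^1\|\nabla u_k\|_{L^1(\Omega)}\,dk\le C\NN(F)$. It remains to apply \eqref{ellgrad} to each $u_k$.
\end{proof}

\subsection{The error made in collapsing}
Let $M^*=[E,\vol K]$, with form domain $\F^*$ and resolvent $R^*(k)$. Then $L^2(M^*)$ is a closed subspace of $L^2(M)$. The orthogonal projection $P$ onto it replaces a function on $K$ by its mean.

\begin{proposition}\label{prop:error}
If $\Rp$ holds on $M$ or on $M^*$, then for $F\in L^2\cap L^p(M)$,
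\[
\int_0^1\big\|\nabla\big(R(k)F-R^*(k)PF\big)\big\|_p\,dk\le C\NN(F).
\]
\end{proposition}

\begin{proof}
Assume $\NN(F)<\infty$. Let $u_k=R(k)F$, $u_k^*=R^*(k)PF$ and $w_k=u_k-u_k^*$. Then
\begin{equation}\label{orth}
\E_k(w_k,\varphi)=0,\qquad\varphi\in\F^* .
\end{equation}
In particular $(\Delta+k^2)w_k=0$ on $E$.

We first estimate $w_k$ near the core. Since $u_k^*$, $u_k-Qu_k$ and $w_k-Qw_k$ belong to $\F^*$, we obtain two expressions for its energy:
\begin{align*}
\E_k(w_k,w_k)&=\E_k(w_k,Qu_k),\\
\E_k(w_k,w_k)&=\E_k(w_k,Qw_k)=\langle F-k^2u_k^*,Qw_k\rangle-\langle\nabla u_k^*,\nabla Qw_k\rangle .
\end{align*}
By \eqref{Q} they imply, respectively,
\[
\|\nabla w_k\|_2\le C\|\nabla u_k\|_{L^2(\Omega_1)},\qquad
\|\nabla w_k\|_2\le C\big(\|F\|_p+\|\nabla u_k^*\|_{L^2(\Omega_1)}\big).
\]
Apply Lemma~\ref{lem:abs} on whichever space satisfies $\Rp$. It follows that $\int_0^1\|\nabla w_k\|_2\,dk\le C\NN(F)$. Hence the $L^1(\Omega_2)$ norms of both $\nabla u_k$ and $\nabla u_k^*$ have integral at most $C\NN(F)$. By \eqref{ellgrad} and the first part of Lemma~\ref{lem:abs},
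\begin{equation}\label{near}
\int_0^1\big(\|\nabla u_k\|_{L^\infty(\Omega_1)}+\|\nabla u_k^*\|_{L^\infty(\Omega_1)}\big)\,dk\le C\NN(F).
\end{equation}

Next, the continuous function $w_k|_K$ has a zero. Otherwise $\pm w_k\ge c>0$ on $K$ for one choice of sign, and $\varphi=\min\{(\pm w_k)_+,c\}\in\F^*$ would contradict \eqref{orth}. Since $K$ is connected and $u_k^*$ is constant on it, the maximum principle gives $\|w_k\|_\infty\le C\|\nabla u_k\|_{L^\infty(\Omega_1)}$. By Lemma~\ref{lem:bdd}, the same bound holds for $\|\nabla w_k\|_{L^p(M\setminus\Omega_1)}$. Together with \eqref{near} this proves the proposition.
\end{proof}

\subsection{A rank one perturbation}\label{sec:rankone}
Let $M=M_1\#M_2$, with $E_i=M_i\setminus K_i$ and $E=E_1\sqcup E_2$. From now on we write
\[
X_i=[E_i,1],\qquad X=X_1\sqcup X_2,\qquad Y=[E,2].
\]
We denote by $o_i$, $g_{i,k}$, $\gamma_i$ the atom, the Green function and its value at the atom for $X_i$. Functions on $Y$ are the functions on $X$ with $u(o_1)=u(o_2)$, and this identification preserves $L^s$ norms and energies. Let $\Pi$ be the projection that averages the values at $o_1$ and $o_2$. Define
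\[
G_k=\begin{cases}g_{1,k}&\text{on }X_1,\\-g_{2,k}&\text{on }X_2,\end{cases}\qquad
\Gamma=\gamma_1+\gamma_2,\qquad \Phi_k=\frac{G_k}{\Gamma(k)},\qquad W(k)=\frac1{k^2\Gamma(k)} .
\]
By Lemma~\ref{lem:gamma}, this $W$ can be used in \eqref{defnu} to compute $\nu=\nu(M_1,M_2)$. It is continuous and nonincreasing, and
\begin{equation}\label{Wprop}
\tfrac12\le W(\lambda)\le W(k)\le(\lambda/k)^2W(\lambda),\qquad 0<k\le\lambda<\infty .
\end{equation}
From \eqref{gbounds} we get, for $1\le s<\infty$,
\begin{equation}\label{Phi}
\|\Phi_k\|_\infty\le1,\quad \|\Phi_k\|_s\le2W(k)^{1/s},\quad \|k^2G_k\|_s\le2W(k)^{-1/s'},\quad \|\nabla\Phi_k\|_2^2\le\frac1{\Gamma(k)} .
\end{equation}

\begin{lemma}
For $k,\kappa>0$ and $f\in L^2(X)$,
\begin{align}
R_Y(k)\Pi f&=R_X(k)f-\langle f,G_k\rangle\Phi_k,\label{krein}\\
G_k&=G_\kappa+(\kappa^2-k^2)R_X(k)G_\kappa,\label{idX}\\
\Phi_k&=\Phi_\kappa+(\kappa^2-k^2)R_Y(k)\Pi\Phi_\kappa .\label{idY}
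\end{align}
\end{lemma}

\begin{proof}
Let $Ju=u(o_1)-u(o_2)$. Then $\F_Y=\F_X\cap\ker J$, $\E_k(G_k,u)=Ju$ and $J\Phi_k=1$. Since $JR_X(k)f=\langle f,G_k\rangle$, the right side of \eqref{krein} lies in $\F_Y$. Its $\E_k$-product with $\varphi\in\F_Y$ is $\langle f,\varphi\rangle$, which proves \eqref{krein}. Equation \eqref{idX} is the resolvent identity. Finally, $\Phi_k-\Phi_\kappa$ lies in $\F_Y$, and its $\E_k$-product with $\varphi\in\F_Y$ is $(\kappa^2-k^2)\langle\Phi_\kappa,\varphi\rangle$. This is \eqref{idY}.
\end{proof}

The function $\Phi_k$ is not a function on $Y$. When one of the summands is parabolic, its gradient is nevertheless in the range of $T_Y$.

\begin{lemma}\label{lem:Psi}
Suppose that $\Gamma$ is unbounded. For every $\kappa\in(0,1]$ there is $\Psi_\kappa\in L^2(Y)$ such that
\[
\nabla\Phi_\kappa=T_Y\Psi_\kappa,\qquad \|\Psi_\kappa\|_s\le C_s\,\kappa\,W(\kappa)^{1/s}\quad(2<s<\infty).
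\]
\end{lemma}

\begin{proof}
Let $\kappa_j=2^{-j}\kappa$. By \eqref{Phi}, $\|\nabla\Phi_{\kappa_j}\|_2\to0$. Since $\|H_Yu\|_2=\|\nabla u\|_2$, the sequence $H_Y(\Phi_\kappa-\Phi_{\kappa_j})$ converges in $L^2$, and its limit $\Psi_\kappa$ satisfies $T_Y\Psi_\kappa=\nabla\Phi_\kappa$. By \eqref{idY}, \eqref{mult}, \eqref{Phi} and \eqref{Wprop},
\[
\|H_Y(\Phi_{\kappa_j}-\Phi_{\kappa_{j+1}})\|_s\le C\kappa_jW(\kappa_j)^{1/s}\le C2^{-j(1-2/s)}\kappa W(\kappa)^{1/s}.
\]
Summing over $j$ gives the estimate.
\end{proof}

\section{$L^p$ boundedness of the Riesz transform}

\subsection{High energies and compact perturbations}

\begin{lemma}\label{lem:high}
If $\Rloc$ holds on one space with exterior $E$, it holds on all of them.
\end{lemma}

\begin{proof}
For a space $Z$ let $\D_Z^\alpha=(1+\Delta_Z)^{-\alpha}L^p(Z)$, with its natural norm. The multiplier theorem shows that $1+\Delta_Z$ has bounded imaginary powers on $L^p$. Hence $\D_Z^{1/2}$ is the complex interpolation space $[L^p(Z),\D_Z^1]_{1/2}$; see \cite[Theorem 1.15.3]{Tr}.

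Let $Z$ and $Z'$ have exterior $E$, and suppose that $\Rloc$ holds on $Z'$. Multiplication by $\phi$ is bounded from $L^p(Z)$ to $L^p(Z')$. It is also bounded from $\D_Z^1$ to $\D_{Z'}^1$, because $\Delta(\phi u)=\phi\Delta u+[\Delta,\phi]u$ and \eqref{ell} controls the commutator. By interpolation,
\[
\|\nabla(\phi u)\|_p\le C\|\phi u\|_{\D_{Z'}^{1/2}}\le C\|u\|_{\D_Z^{1/2}} .
\]
Let $O=(\Omega_1)_Z$, a bounded smooth open set. Restriction to $O$ maps $L^p(Z)$ to $L^p(O)$. By \eqref{ell}, used on each part if $Z$ is a disjoint union, it maps $\D_Z^1$ to $W^{2,p}(O)$. Hence it maps $\D_Z^{1/2}$ to $W^{1,p}(O)$. Since $\phi=1$ outside $\Omega_1$, we conclude that $\|\nabla u\|_p\le C\|u\|_{\D_Z^{1/2}}$.
\end{proof}

\begin{proposition}\label{prop:collapse}
Let $K$ be a core of a manifold $M$, let $E=M\setminus K$, and let $m>0$. Then $\Rp$ holds on $M$ if and only if it holds on $[E,m]$.
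\end{proposition}

\begin{proof}
First let $m=\vol K$. Suppose that $\Rp$ holds on one of $M$ and $M^*$, and let $Z$ be the other. Apply Proposition~\ref{prop:error} to $F=S_Zf$. With \eqref{smooth} and \eqref{multR} it gives $\|\nabla L_\eta Sf\|_p\le C\|f\|_p$ on $Z$. By Lemmas~\ref{lem:high} and~\ref{lem:split}, $\Rp$ holds on $Z$.

It remains to change the mass. Suppose that $\Rp$ holds on $[E,m]$, with resolvent $R(k)$, and let $R'(k)$ be the resolvent on $[E,m']$. Comparing the two weak formulations gives
\[
R'(k)f=R(k)f+a(k)R(k)\delta,\qquad a(k)=(m'-m)\big(f-k^2R'(k)f\big)(o).
\]
Since $o$ is an atom, $|a(k)|\le C\|f\|_p$ and $\delta\in L^2\cap L^p$. So \eqref{multR} bounds $\nabla\int_\eta^1R'(k)f\,dk$ in $L^p$ by $C\|f\|_p$. The same two lemmas give $\Rp$ on $[E,m']$.
\end{proof}

This proves Theorem~\ref{thm:main} for $l=1$. For $l=2$ we return to the notation of Section~\ref{sec:rankone}. By Proposition~\ref{prop:collapse}, $\Rp$ on $M$ is equivalent to $\Rp$ on $Y$, and condition (i) is equivalent to $\Rp$ on $X$. By \eqref{krein}, the low energy Riesz transforms of $X$ and $Y$ differ by
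\[
B_\eta f=\int_\eta^1\langle f,G_k\rangle\,\nabla\Phi_k\,dk .
\]
Lemmas~\ref{lem:split} and~\ref{lem:high}, with \eqref{multR}, therefore give the following.

\begin{lemma}\label{lem:transfer}
If $\Rp$ holds on one of $X$ and $Y$, and $\sup_\eta\|B_\eta\|_{p\to p}<\infty$, then $\Rp$ holds on both.
\end{lemma}

\subsection{Low energies: two $p$-hyperbolic summands}
In this case the relevant property of the Green functions is
\begin{equation}\label{I}
b:=\int_0^1|G_k|\,dk\in L^{p'}(X).
\end{equation}

\begin{proposition}\label{prop:hyp}
\begin{enumerate}[\rm(a)]
\item If \eqref{I} holds, then $\Rp$ on $X$ is equivalent to $\Rp$ on $Y$.
\item If $\Rp$ holds on $X$, and $M_1$ and $M_2$ are $p$-hyperbolic, then \eqref{I} holds.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Suppose that $\Rp$ holds on one of the two spaces. The function $\Phi_k$ is bounded by $1$ and solves $(\Delta+k^2)\Phi_k=0$ on $E$. By Lemma~\ref{lem:bdd}, and \eqref{ell} near $\partial E$, we have $\|\nabla\Phi_k\|_p\le C$ for $k\le1$. Hence $\|B_\eta f\|_p\le C\langle|f|,b\rangle\le C\|f\|_p$, and Lemma~\ref{lem:transfer} applies.

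(b) Let $0\le f\in L^2\cap L^p(X_i)$ and $u=L_\eta f$. By \eqref{multR}, $u\in W^{1,p}(M_i)$. Lemma~\ref{lem:gamma}(b) gives
\[
\int_\eta^1\langle f,g_{i,k}\rangle\,dk=u(o_i)\le C\|\nabla u\|_p\le C\|f\|_p .
\]
Let $\eta\to0$ and use duality.
\end{proof}

\subsection{Low energies: small joint dimension}
Here the integral defining $B_\eta$ need not converge in operator norm as $\eta\to0$. We group the energies according to the size of $W$.

\begin{proposition}\label{prop:thin}
If $\nu<p'$, then $\Rp$ on $X$ is equivalent to $\Rp$ on $Y$.
\end{proposition}

\begin{proof}
Suppose that $\Rp$ holds on $Z\in\{X,Y\}$. By Lemma~\ref{lem:transfer} it suffices to bound $B_\eta$. Choose $2<s_0<p<s_1<\infty$ and $d$ with $\nu<d<s_1'$. For $n\in\Z$ let
\[
I_n=\{k\in[\eta,1]:2^n\le W(k)<2^{n+1}\}.
\]
These are intervals, and we consider only the finitely many that are nonempty.

Let $f\ne0$, let $f^*$ be its decreasing rearrangement, and put $\alpha_n=2^{1-n}\int_0^{2^n}f^*$. Hardy's inequality gives
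\begin{equation}\label{hardy}
\sum_n2^n\alpha_n^p\le C\|f\|_p^p .
\end{equation}
For $k\in I_n$ we have $\|k^2G_k\|_\infty\le2^{-n}$ and $\|k^2G_k\|_1\le2$. By the rearrangement inequality, $\langle f,k^2G_k\rangle=\alpha_na(k)$ with $|a(k)|\le1$. Thus
\[
B_\eta f=\sum_n\alpha_n\xi_n,\qquad \xi_n=\int_{I_n}a(k)k^{-2}\,\nabla\Phi_k\,dk .
\]
We claim that there are $v_n\in L^2(Z)$ with
\begin{equation}\label{atoms}
\xi_n=T_Zv_n,\qquad \|v_n\|_s\le C2^{n/s}\quad\text{for }s=s_0,s_1,
\end{equation}
where $C$ does not depend on $n$, $\eta$ or $a$.

\smallskip\noindent\underline{The case $Z=X$.} Let $\kappa=\sup I_n$, so that $W(\kappa)\simeq2^n$. We have $W(\kappa)\le C(\lambda/\kappa)^dW(\lambda)$ for $\kappa\le\lambda\le1$, and this extends to $\lambda>1$ because $W\ge1/2$. Since $\Delta R(\lambda)G_\kappa=\Delta R(\kappa)G_\lambda$, formulas \eqref{sqrt}, \eqref{contr} and \eqref{Phi} give
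\begin{align*}
\|HG_\kappa\|_s&\le C\kappa\|G_\kappa\|_s+C\int_\kappa^\infty\|G_\lambda\|_s\,d\lambda\\
&\le CW(\kappa)^{-1/s'}\Big(\frac1\kappa+\int_\kappa^\infty\Big(\frac\lambda\kappa\Big)^{d/s'}\frac{d\lambda}{\lambda^2}\Big)\le\frac C\kappa\,2^{-n/s'}.
\end{align*}
The last step uses $d<s'$. As $k^{-2}\Phi_k=W(k)G_k$, identity \eqref{idX} shows that $\xi_n=T_Xv_n$ with
\[
v_n=\Big(\int_{I_n}a(k)W(k)\,dk\Big)HG_\kappa+H\int_{I_n}a(k)W(k)(\kappa^2-k^2)R_X(k)G_\kappa\,dk .
\]
The first term has norm at most $C2^n\kappa\|HG_\kappa\|_s\le C2^{n/s}$. By \eqref{mult} and \eqref{Phi}, the second has norm at most $C2^n\|\kappa^2G_\kappa\|_s\le C2^{n/s}$.

\smallskip\noindent\underline{The case $Z=Y$.} Since $\nu<2$, the function $\Gamma$ is unbounded, and Lemma~\ref{lem:Psi} applies. This time let $\kappa=\inf I_n$. By \eqref{idY}, $\xi_n=T_Yv_n$ with
\[
v_n=\Big(\int_{I_n}\frac{a(k)}{k^2}\,dk\Big)\Psi_\kappa+H\int_{I_n}a(k)\Big(\frac{\kappa^2}{k^2}-1\Big)R_Y(k)\Pi\Phi_\kappa\,dk .
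\]
The first term has norm at most $\kappa^{-1}\|\Psi_\kappa\|_s\le C2^{n/s}$. By \eqref{mult} and \eqref{Phi}, the second has norm at most $C\|\Phi_\kappa\|_s\le C2^{n/s}$. This proves \eqref{atoms}.

\smallskip
Now keep the $v_n$ fixed. By \eqref{atoms}, $\|\sum\beta_nv_n\|_s\le C\sum2^{n/s}|\beta_n|$ for all sequences $(\beta_n)$ and $s=s_0,s_1$. Real interpolation of these weighted $\ell^1$ spaces \cite[Theorems 5.6.1 and 5.2.1]{BL} gives
\[
\Big\|\sum_n\beta_nv_n\Big\|_p\le C\Big(\sum_n2^n|\beta_n|^p\Big)^{1/p}.
\]
Since $B_\eta f=T_Z\sum\alpha_nv_n$, we conclude from $\Rp$ on $Z$ and \eqref{hardy} that $\|B_\eta f\|_p\le C\|f\|_p$.
\end{proof}

Propositions~\ref{prop:collapse}, \ref{prop:hyp} and~\ref{prop:thin} show that (i) and (ii) are sufficient when $l=2$.

\section{Unboundedness of the Riesz transform in all other cases}

We now assume $\Rp$ on $Y$ and deduce (i) and (ii). The argument depends on whether $\Gamma$ is bounded.

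\subsection{At least one parabolic summand}

\begin{proposition}\label{prop:necpar}
If $\Gamma$ is unbounded and $\Rp$ holds on $Y$, then $\nu<p'$.
\end{proposition}

\begin{proof}
Put $U(k)=k^{p-2}\Gamma(k)^{p-1}=k^{-p}W(k)^{1-p}$. Lemma~\ref{lem:Psi} and $\Rp$ give
\begin{equation}\label{upper}
\|\nabla G_k\|_p^p\le C\,\Gamma(k)^pk^pW(k)=CU(k),\qquad0<k\le1 .
\end{equation}
Fix $k$. Let $D$ be the function on $X$ equal to $\gamma_i(k)-g_{i,k}$ on $X_i$, and let
\[
A_\lambda=\{\Gamma(\lambda)/64<D<\Gamma(\lambda)/16\}.
\]
We claim that
\begin{equation}\label{lower}
U(\lambda)\le C(k/\lambda)^pU(k)+C\int_{A_\lambda}|\nabla G_k|^p,\qquad k\le\lambda\le1 .
\end{equation}
If $W(k)<4W(\lambda)$, the first term on the right suffices. Otherwise choose $i$ with $\gamma_i(\lambda)\ge\Gamma(\lambda)/2$. Then
\[
k^2\gamma_i(k)\le k^2\Gamma(k)\le\tfrac14\lambda^2\Gamma(\lambda)\le\tfrac12\lambda^2\gamma_i(\lambda).
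\]
So Lemma~\ref{lem:key} applies on $X_i$, and its set $A$ lies in $A_\lambda$. This proves \eqref{lower}.

We use \eqref{lower} twice. First, with \eqref{upper} it gives $U(\lambda)\le CU(k)$ whenever $k\le\lambda\le1$. In other words,
\[
\Gamma(\lambda_2)\le C(\lambda_1/\lambda_2)^{(p-2)/(p-1)}\,\Gamma(\lambda_1),\qquad0<\lambda_1\le\lambda_2\le1 .
\]
If $A_{\lambda_1}$ meets $A_{\lambda_2}$, then $\Gamma(\lambda_1)<4\Gamma(\lambda_2)$, and hence $\lambda_2/\lambda_1\le C$. Therefore $\int_k^11_{A_\lambda}\,d\lambda/\lambda\le C$ at every point of $X$. Second, we integrate \eqref{lower} against $d\lambda/\lambda$ and use \eqref{upper} again. For some $\epsilon\in(0,1)$ this gives
\[
\widetilde U(k):=U(1)+\int_k^1U(\lambda)\frac{d\lambda}\lambda\le\frac1\epsilon\,U(k),\qquad 0<k\le1 .
\]

Since $-k\widetilde U'(k)=U(k)$, the function $k^\epsilon\widetilde U(k)$ is nonincreasing. Also $U\le C\widetilde U$, because $\lambda^pU(\lambda)$ is nondecreasing. Hence $U(\lambda)\le C(k/\lambda)^\epsilon U(k)$ for $k\le\lambda\le1$. This is \eqref{defnu} with $d=(p-\epsilon)/(p-1)<p'$.
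\end{proof}

\subsection{Two non-parabolic summands}
The next proof is the only one that uses \cite{CJLL}. Theorem 5.1 of that paper concerns a closed, densely defined operator $\nabla$, from $L^2$ functions to $L^2$ sections, such that $\nabla^*\nabla$ generates a sub-Markovian semigroup and $\nabla u=0$ almost everywhere on $\{u=0\}$. It states that the associated Riesz transform is bounded on $L^s$ for $1<s\le2$. These hypotheses hold on each $X_i$.

\begin{proposition}\label{prop:necnonpar}
If $\Gamma$ is bounded and $\Rp$ holds on $Y$, then \eqref{I} holds, and $M_1$ and $M_2$ are $p$-hyperbolic.
\end{proposition}

\begin{proof}
Fix $\varphi\in C_c^\infty(M_1)$ equal to $1$ on $K_1$, and regard it as a function on $X$ that vanishes on $X_2$. Let $f\in L^2\cap L^p(X)$ be nonnegative on $X_1$ and nonpositive on $X_2$, and put $u_k=R_Y(k)\Pi f$. Taking the $\E_k$-product of \eqref{krein} with $\varphi$ gives
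\[
\frac{\langle|f|,|G_k|\rangle}{\Gamma(k)}=\langle f-k^2u_k,\varphi\rangle-\langle\nabla u_k,\nabla\varphi\rangle .
\]
By \eqref{multR}, the integral of the right side over $[\eta,1]$ is at most $C\|f\|_p$. Since $\Gamma$ is bounded, \eqref{I} follows by duality.

Now work on $X_i$, and write $g_k=g_{i,k}$. By \eqref{I} and the bound $\|g_\lambda\|_{p'}\le\lambda^{-2}$, the function $b_i=\int_0^\infty g_\lambda\,d\lambda$ is in $L^{p'}$. By \eqref{sqrt},
\[
Hg_k=\lim_{\eta\to0}\frac2\pi\,\Delta R(k)\int_\eta^\infty g_\lambda\,d\lambda\qquad\text{in }L^2 .
\]
So \eqref{contr} and Fatou's lemma give $\|Hg_k\|_{p'}\le2\|b_i\|_{p'}$. The theorem quoted above then gives $\|\nabla g_k\|_{p'}\le C$. Moreover $kg_k\le b_i$, since $g_\lambda$ is nonincreasing in $\lambda$. For $u\in C_c^\infty(M_i)$ constant on $K_i$, equation \eqref{green} now yields
\[
|u(o_i)|\le C\|\nabla u\|_p+k\|b_i\|_{p'}\|u\|_p .
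\]
Let $k\to0$ and apply Lemma~\ref{lem:gamma}(b).
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $l=1$, and sufficiency for $l=2$, were proved in the previous section. Let $l=2$, and suppose that $\Rp$ holds on $M$, hence on $Y$. If $\Gamma$ is unbounded, Proposition~\ref{prop:necpar} gives (ii), and Proposition~\ref{prop:thin} then gives $\Rp$ on $X$. If $\Gamma$ is bounded, Proposition~\ref{prop:necnonpar} gives (ii) and \eqref{I}, and Proposition~\ref{prop:hyp}(a) gives $\Rp$ on $X$. In both cases (i) follows from Proposition~\ref{prop:collapse}.

Let $l\ge3$. The cores in \eqref{defM} can be enlarged at will. So, if $M'$ is any connected sum of some of the $M_i$, then $M$ is a connected sum of $M'$ and the remaining summands.

Suppose that $\Rp$ holds on $M$. The case of two summands lets us discard summands one at a time. Thus $\Rp$ holds on every $M_i\#M_j$, and one more application of that case gives (i) and (ii).

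Conversely, assume (i) and (ii). By induction, $\Rp$ holds on $M'=M_1\#\cdots\#M_{l-1}$. If $M_l$ and some $M_i$ with $i<l$ are both $p$-hyperbolic, then $M'$ is $p$-hyperbolic by Lemma~\ref{lem:gamma}(c). Otherwise $\nu(M_i,M_l)<p'$ for all $i<l$. The same lemma gives $\gamma_{M'}+\gamma_{M_l}\simeq\min_{i<l}(\gamma_{M_i}+\gamma_{M_l})$, and therefore
\[
\nu(M',M_l)\le\max_{i<l}\nu(M_i,M_l)<p' .
\]
In either case the pair $M',M_l$ satisfies (i) and (ii), so $\Rp$ holds on $M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vol}]
Two-sided Gaussian bounds are equivalent to volume doubling together with the scale-invariant Poincar\'e inequality. Under these conditions $M_i$ is $p$-hyperbolic if and only if $\int_1^\infty(r/V_i(r))^{1/(p-1)}dr<\infty$; see \cite{Ho,CHS}. So \eqref{vol1} says exactly that $M_i$ and $M_j$ are both $p$-hyperbolic.

For $t\ge1$ the heat kernel of $M_i$ is comparable to $1/V_i(\sqrt t)$ on $K_i\times K_i$. Integrating against $e^{-k^2t}\,dt$, we find
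\[
\gamma_{M_i}(1/R)+\gamma_{M_j}(1/R)\simeq I(R):=1+\int_1^R\frac{r\,dr}{v(r)},\qquad R\ge1 .
\]
Since $v$ is nondecreasing, $I(R)\ge cR^2/v(R)$. If \eqref{vol2} holds, the reverse inequality follows by integration, because $d<2$. If instead $\nu(M_i,M_j)<p'$, there is $\Lambda>1$ with $I(\Lambda R)\ge2I(R)$ for all $R\ge1$, and then
\[
I(R)\le\int_R^{\Lambda R}\frac{r\,dr}{v(r)}\le\frac{\Lambda^2R^2}{v(R)} .
\]
Under either assumption we therefore have $W(1/R)\simeq v(R)$. So \eqref{vol2} is equivalent to $\nu(M_i,M_j)<p'$, and the first statement follows from Theorem~\ref{thm:main}.

Finally, if $V_i(r)\simeq r^{d_i}$ and $i<j$, then \eqref{vol1} means $p<d_i$ and \eqref{vol2} means $p<d_i'$.
\end{proof}

\end{document}
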